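\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\def\R{\mathbb R}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\B{\mathbb B}
\def\E{\mathcal E}
\def\id{\operatorname{id}}
\def\diam{\operatorname{diam}}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\numberwithin{equation}{section}
\begin{document}

\title{Wandering domains of uniformly quasiregular maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sullivan proved that rational functions have no wandering domains, and
Fatou proved that they have only finitely many attracting cycles.
We show that both theorems fail for uniformly quasiregular self-maps of
the $n$-sphere, in every dimension $n\ge 3$ and every degree $d\ge 3$.
Our maps are of polynomial type and have infinitely many disjoint orbits
of wandering domains, consisting of round balls. The Hausdorff dimension
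of the Julia set can be made arbitrarily close to $n-1$, the threshold
below which wandering domains cannot occur.
\end{abstract}
\maketitle

\section{Introduction}
Iwaniec and Martin~\cite{IM} discovered that in every dimension $n\ge 3$
there are non-injective quasiregular maps $f\colon S^n\to S^n$ whose
iterates $f^k$ are all $K$-quasiregular with the same~$K$. Here
$S^n=\R^n\cup\{\infty\}$. Such maps are called \emph{uniformly
quasiregular}. For $n=2$ they are the quasiconformal conjugates of rational
functions~\cite{Hinkkanen}, and for $n\ge3$ they take the place of
rational functions in an iteration theory of Fatou-Julia type;
see~\cite{Bergweiler10,HMM}. The Fatou set is the largest open set in which
the iterates form a normal family, and the Julia set $J(f)$ is its
complement. Both sets are completely invariant. A component $U$ of the Fatou
set is a \emph{wandering domain} if the sets $f^k(U)$, $k\ge 0$, lie in
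pairwise distinct components.

Some theorems about rational functions which fail for quasiregular maps are
restored by the uniform bound on the dilatation. For example,
Bergweiler~\cite{BergweilerSize} showed that the suitably defined Julia set
of a quasiregular map whose degree exceeds its dilatation may have Hausdorff
dimension zero, while by a theorem of Fletcher and Nicks~\cite{FN} the
dimension is positive in the uniformly quasiregular case. A basic question
is whether the two fundamental finiteness theorems of complex dynamics
persist for uniformly quasiregular maps. These are Sullivan's
theorem~\cite{Sullivan} that a rational function has no wandering domains,
and Fatou's theorem that it has only finitely many attracting cycles.

Without uniformity wandering domains do occur. Nicks~\cite{Nicks13} gave an
example of finite degree in the plane, and Burkart, Fletcher and
Nicks~\cite{BFN} gave one of transcendental type in~$\R^3$. On the other
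hand, the first uniformly quasiregular maps in dimension $n\ge3$ with
infinitely many Fatou components were found only recently, by Martin and
Peltonen~\cite{MP} and by Fletcher and Martin~\cite{FM1}. Fletcher and Martin
also proved that both finiteness theorems hold for uniformly quasiregular
maps which expand uniformly near the Julia set. To our knowledge the general
case has remained open.

We show that both theorems are false in every dimension $n\ge 3$, even for
the analogues of polynomials. Recall that a quasiregular map
$f\colon\R^n\to\R^n$ is of \emph{polynomial type} if $f(x)\to\infty$ as
$x\to\infty$, in which case it is a quasiregular self-map of $S^n$
fixing~$\infty$. An attracting cycle is \emph{superattracting} if it
contains a branch point.

\begin{theorem}\label{thm1}
Let $n\ge 3$ and $d\ge 3$. Then there exists a uniformly quasiregular map
$f\colon\R^n\to\R^n$ of polynomial type and degree $d$ which has
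\begin{itemize}
\item[(i)] infinitely many wandering domains with pairwise disjoint forward
orbits,
\item[(ii)] infinitely many superattracting cycles.
\end{itemize}
These wandering domains and all their forward images are Euclidean balls.
\end{theorem}

Sullivan's theorem corresponds to the Ahlfors finiteness theorem for
Kleinian groups, so Theorem~\ref{thm1} may be compared with the failure of
the latter in higher dimensions, found by Kapovich and
Potyagailo~\cite{KP}.

One may ask how small the Julia set of such a map can be. A compact set of
Hausdorff dimension less than $n-1$ does not separate~$S^n$. Thus if
$\dim J(f)<n-1$, then the Fatou set is connected and there are no wandering
domains. This threshold is sharp.

\begin{theorem}\label{thm2}
For every $\varepsilon>0$ the map in Theorem~\ref{thm1} can be chosen such
that
\[
n-1\le \dim J(f)<n-1+\varepsilon .
\]
\end{theorem}

The construction rests on two observations. The first is that for $n\ge3$
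the winding map of degree two is branched along a whole line, and that in
infinitely many disjoint balls centered on this line it can be replaced by a
uniformly quasiregular power map without changing the degree. An orbit may
then visit the centers of these balls one after the other. Between the visits
it spends longer and longer times near a repelling fixed point, but the
contraction of the power maps outweighs this expansion. Orbits passing
through infinitely many regions of strong contraction are a familiar source
of wandering domains of transcendental entire functions; see, for
example,~\cite{Bishop,KS}. Here this mechanism works in finite degree.

The map obtained in this way need not be uniformly quasiregular, since other
orbits leave and re-enter the chain of power maps infinitely often and may
pick up dilatation each time. The second observation is that the points
which can re-enter lie in a family of pairwise disjoint topological balls,
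accumulating at the boundary of the wandering domain. On all of these the map
can be corrected simultaneously, with bounded dilatation, so that every such
re-entry is conformal.

We also use the conformal trap idea of Iwaniec and Martin~\cite{IM} and a
variant of the power maps of Mayer~\cite{Mayer}. The map from which we start
(Lemma~\ref{base}) is related to the polynomial type maps with Cantor Julia
sets of Nicks~\cite{Nicks26}, but has a preperiodic branch point in its Julia
set, as does an example of Fletcher and Martin~\cite{FM2}.

The orbits of our wandering domains meet the branch set infinitely often. We
do not know whether this is necessary, nor whether degree $2$ is possible in
Theorem~\ref{thm1}.

\section{Preliminaries for the proof of Theorem~\ref{thm1}}\label{prelim}
Throughout, $n\ge3$ and $\N=\{1,2,\dots\}$. We write $B(a,r)$ for the open
ball with center $a$ and radius $r$ and put $\B=B(0,1)$. If $E=B(a,r)$, then
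$\widehat E=B(a,2r)$. Similarities and quasiconformal maps are always
sense-preserving. A homeomorphism of $\R^n$ is \emph{supported} in an open
set $\Omega$ if it is the identity outside a compact subset of~$\Omega$. By
$c$ and $C$ we denote positive constants which depend only on $n$ and may
change from one occurrence to the next. We fix a smooth function
$\chi\colon\R^n\to[0,1]$ with compact support in $\B$ such that $\chi=1$ on
$\overline B(0,\frac12)$ and $|\nabla\chi|\le 3$.

Our references for quasiregular and quasiconformal maps
are~\cite{Rickman,Vaisala}. A non-constant quasiregular map $f$ is
differentiable with positive Jacobian almost everywhere, and preimages of null
sets are null sets. Hence the chain rule holds almost everywhere. Moreover,
two quasiregular maps have the same derivative almost everywhere on the set
where they agree. We measure distortion by
\[
H(x,f)=\|f'(x)\|\,\|f'(x)^{-1}\|
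\quad\text{and}\quad
H(f)=\operatorname*{ess\,sup}_x H(x,f).
\]
These quantities are submultiplicative under composition, and a family of
non-constant quasiregular maps has bounded dilatation if and only if $H$ is
bounded on it.

\begin{lemma}\label{glue}
Let $V_1,V_2,\dots$ be pairwise disjoint open subsets of a ball and let
$\Theta_j$ be $K$-quasiconformal and supported in~$V_j$. Then the map which
equals $\Theta_j$ on $V_j$ for all $j$ and is the identity elsewhere is
$K$-quasiconformal.
\end{lemma}
\begin{proof}
The maps $\Theta_1\circ\dots\circ\Theta_j$ are $K$-quasiconformal, equal the
identity outside the ball and converge pointwise to the map in question. The
conclusion follows from the compactness of normalized families of
$K$-quasiconformal maps \cite[\S\S 19--21]{Vaisala}.
\end{proof}

The disc theorem (see \cite{Palais} or \cite[Chapter~8, Theorem~3.1]{Hirsch})
says that if $\varphi$ and $\psi$ are smooth sense-preserving embeddings of
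$\overline\B$ into a domain $\Omega\subset\R^n$, then $\psi=\Psi\circ\varphi$
for some diffeomorphism $\Psi$ supported in~$\Omega$. We need a slight
extension. By a \emph{chart} in $\Omega$ we mean a quasiconformal map from a
neighborhood of $\overline\B$ into $\Omega$ which is a smooth diffeomorphism
near at least one point of~$\B$. Charts are called \emph{disjoint} if the
images of $\overline\B$ are pairwise disjoint.

\begin{lemma}\label{disc}
Let $\varphi_1,\dots,\varphi_m$ and $\psi_1,\dots,\psi_m$ be two systems of
disjoint charts in a domain~$\Omega$. Then there exists a quasiconformal map
$\Psi$ supported in $\Omega$ such that $\Psi\circ\varphi_k=\psi_k$ on
$\overline\B$ for all~$k$.
\end{lemma}
\begin{proof}
For smooth embeddings we apply the disc theorem $m$ times, noting that a
domain remains connected if finitely many disjoint smooth closed balls are
removed. In general, choose $r>1$ such that the sets $\varphi_k(B(0,r))$ are
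defined and disjoint. Let $\theta_k$ be a diffeomorphism supported in
$B(0,r)$ which maps $\overline\B$ into an open set where $\varphi_k$ is a
smooth diffeomorphism. The maps $\varphi_k\circ\theta_k\circ\varphi_k^{-1}$,
extended by the identity, define a quasiconformal map supported in $\Omega$
which takes each $\varphi_k$ to the smooth embedding
$\varphi_k\circ\theta_k$ of~$\overline\B$. The same can be done for
the~$\psi_k$, and this reduces the lemma to the smooth case.
\end{proof}

The \emph{winding map} is the quasiregular map of degree two given by
\[
w(y,r\cos\vartheta,r\sin\vartheta)=(y,r\cos2\vartheta,r\sin2\vartheta),
\quad y\in\R^{n-2}.
\]
Its fibers are the orbits of the half-turn
$\iota(y,x_{n-1},x_n)=(y,-x_{n-1},-x_n)$. Let $L=\R e_1$ be the first
coordinate axis. Since $n\ge3$, we have
\begin{equation}\label{w}
|w(x)|=|x|\quad\text{and}\quad w(a+tx)=a+tw(x)
\quad\text{for } a\in L \text{ and } t>0.
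\end{equation}

Next we fix a Zorich map. Let $\tau\colon\R\to[-1,1]$ be the even
$2$-periodic function with $\tau(t)=2t-1$ for $0\le t\le1$. For
$u\in\R^{n-1}$ and $t\in\R$ put
\[
h(u)=\Bigl(\tau(u_1),\dots,\tau(u_{n-1}),
(-1)^{\lfloor u_1\rfloor+\dots+\lfloor u_{n-1}\rfloor}
\bigl(1-\max_j|\tau(u_j)|\bigr)\Bigr)
\]
and
\[
Z(u,t)=e^t\frac{h(u)}{|h(u)|}.
\]
Thus $h$ maps the unit cube onto the upper half of the boundary of a double
pyramid and is continued by reflections. The map
$Z\colon\R^n\to\R^n\setminus\{0\}$ is quasiregular and onto. Its fibers are
the orbits of the group $\Gamma$ of all isometries
\[
(u,t)\mapsto(\pm u_1+2k_1,\dots,\pm u_{n-1}+2k_{n-1},t),\quad k_j\in\Z,
\]
with an even number of minus signs. The stabilizer of $(u,t)$ is trivial if
at most one $u_j$ is an integer. It is generated by a half-turn if exactly
two of them are integers.

Let $\Lambda$ be the union of the hyperplanes $u_j=k$ and $u_i\pm u_j=k$,
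where $k\in\Z$ and $i\ne j$. Then $Z(\Lambda)$ is contained in the union
$\Lambda'$ of the finitely many hyperplanes $x_n=0$ and $x_i=\pm x_j$. As $h$
is piecewise affine and periodic, $Z$ is smooth outside $\Lambda$ and
satisfies
\begin{equation}\label{Z}
\|Z'\|\le Ce^t,\quad \|Z''\|\le Ce^t\quad\text{and}\quad
\|(Z')^{-1}\|\le Ce^{-t}
\end{equation}
there.

For an integer $d\ge2$ we put $\alpha_d=d^{1/(n-1)}$ and
\[
A_d(u,t)=\bigl((-1)^n d\,u_{n-1},u_1,\dots,u_{n-2},\alpha_d t\bigr).
\]
Then $\det A_d>0$, and $A_d^{n-1}$ is a similarity with ratio~$d$. Thus
$\alpha_d^{-m}\|A_d^m\|$ is bounded for $m\in\Z$. Moreover,
$A_d\Gamma A_d^{-1}$ is a subgroup of $\Gamma$ of index~$d$. As
in~\cite{Mayer}, the equations
\[
P_d\circ Z=Z\circ A_d\quad\text{and}\quad P_d(0)=0
\]
therefore define a continuous map $P_d\colon\R^n\to\R^n$ of degree~$d$, and
\begin{equation}\label{P}
|P_d(x)|=|x|^{\alpha_d}\quad\text{and}\quad
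P_d(tx)=t^{\alpha_d}P_d(x)\quad\text{for } t>0.
\end{equation}
Outside finitely many hyperplanes $P_d$ is a smooth local diffeomorphism, and
by~\eqref{Z} its derivative is bounded on bounded sets. Hence $P_d$ is locally
Lipschitz. Since $H(P_d^m)\le H(Z)^2H(A_d^m)$, it is uniformly quasiregular.
We abbreviate
\[
P=P_2,\quad A=A_2\quad\text{and}\quad \alpha=\alpha_2=2^{1/(n-1)}.
\]
The reason for using a power map of degree two is that it can be inserted
into the winding map.

\begin{lemma}\label{insert}
There exists a quasiconformal map $\Phi$ supported in $\B$ which maps
$\overline B(0,\frac12)$ onto itself and satisfies
$\Phi(w(y))=\frac12P(2y)$ for $|y|\le\frac12$.
\end{lemma}
\begin{proof}
The group $A^{-1}\Gamma A$ is generated by $\Gamma$ and the translation
$u_{n-1}\mapsto u_{n-1}+1$, which changes the signs of the last two
coordinates of~$Z$. Hence the fibers of $P$ are the orbits of~$\iota$, so that
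$P=\Phi_0\circ w$ with a homeomorphism $\Phi_0$ of~$\R^n$. It is
quasiconformal outside the fixed subspace of~$\iota$, and thus
everywhere~\cite[Theorem~35.1]{Vaisala}. Also,
$\Phi_0(\overline\B)=\overline\B$. Now apply Lemma~\ref{disc} to the charts
$x\mapsto x/2$ and $x\mapsto\Phi_0(x)/2$ in~$\B$.
\end{proof}

The next lemma provides the correction mentioned in the introduction. It is
essential that the constants do not depend on~$m$.

\begin{lemma}\label{straight}
Let $m\in\N$ and $E=B(a,r)$, where $a\in L$ and $4r\le|a|$. Then
$P^{-m}(\widehat E)$ has $2^m$ components, and $P^m$ maps each of them
homeomorphically onto~$\widehat E$. Each of the inverse branches $\psi$
satisfies $H(\psi)\le C$ and
\begin{equation}\label{diam}
\diam\psi(\widehat E)\le C\alpha^{-m}\frac{r}{|a|}\,|a|^{1/\alpha^m}.
\end{equation}
Moreover, there exists a quasiconformal map $\theta$ supported in
$\widehat E$ such that $H(\theta)\le C$ and $\psi\circ\theta$ is a similarity
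on~$E$.
\end{lemma}
\begin{proof}
By~\eqref{P} we may assume that $|a|=1$. If $x=Z(u,t)\in\widehat E$, then
$|t|<\log 2$ and $|x_j|<\frac12<|x_1|$ for $j\ge2$, so that none of
$u_2,\dots,u_{n-1}$ is an integer. Thus $\Gamma$ acts freely on
$Z^{-1}(\widehat E)$ and $Z$ is a covering over~$\widehat E$. For each branch
$\zeta$ of $Z^{-1}$ on $\widehat E$ the map
\[
\psi=Z\circ A^{-m}\circ\zeta
\]
satisfies $P^m\circ\psi=\id$ and is therefore injective and open. The images
of these maps cover $P^{-m}(\widehat E)$. Hence the proper map $P^m$ is a
covering over~$\widehat E$, and its $2^m$ inverse branches have this form. We
have $H(\psi)\le H(P^m)\le C$. By~\eqref{Z}, the maps $A^{-m}\circ\zeta$ and
$\psi$ are Lipschitz with constant $C\alpha^{-m}$, which gives~\eqref{diam}.

The ball $E$ contains a ball $E_1$ of radius $cr$ which does not
meet~$\Lambda'$. By~\eqref{Z}, the set $A^{-m}(\zeta(E_1))$ contains a ball
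of radius $c\alpha^{-m}r$. This ball meets at most $C$ of the hyperplanes
forming~$\Lambda$, so it contains a ball of comparable radius which does not
meet~$\Lambda$. Pulling back by $A^{-m}\circ\zeta$ we obtain a ball
$B(x_0,cr)\subset E$ on which $\psi$ is smooth. With $T=\psi'(x_0)$ we deduce
from~\eqref{Z} that
\[
\|T\|\le C\alpha^{-m},\quad \|T^{-1}\|\le C\alpha^m\quad\text{and}\quad
\|\psi''\|\le C\alpha^{-m}\ \text{ on } B(x_0,cr).
\]
Translating and dilating by $1/r$ in both domain and range, we may now assume
that $x_0=\psi(x_0)=0$ and $r=1$. We still denote the center of $E$ by~$a$.
Then $\xi=T^{-1}\circ\psi$ satisfies $\xi(0)=0$, $\xi'(0)=\id$ and
$\|\xi''\|\le C$ on $B(0,c)\subset E$.

We construct $\theta$ in three steps. First, put
\[
\xi_1(x)=\xi(x)+\chi(x/\eta)(x-\xi(x)).
\]
For a small $\eta>0$ depending only on $n$, both $\xi'$ and $\xi_1'$ differ
from the identity by at most $C\eta\le\frac12$ on $\overline B(0,\eta)$. So
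$\xi$ and $\xi_1$ are injective on this ball. As they agree near its boundary,
they have the same image. Thus $\theta_1=\xi^{-1}\circ\xi_1$ extends to a
diffeomorphism supported in $B(0,\eta)$ with $H(\theta_1)\le 9$, and
$\psi\circ\theta_1=T$ on $B(0,\eta/2)$.

Second, the polar decomposition yields
$\|T\|\,T^{-1}=\exp(Q_1)\exp(Q_2)$ with matrices $Q_j$ satisfying
$\|Q_j\|\le C$. Let $\theta_2$ be the corresponding composition of the
time-one maps of the vector fields $\chi(x/\eta)Q_jx$. There is $\eta'\in(0,1)$
depending only on $n$ such that $\theta_2$ agrees with $\|T\|\,T^{-1}$ on
$B(0,\eta')$ and maps this ball into $B(0,\eta/2)$.

Third, let $\theta_3$ be the flow of the vector field $-\chi((x-a)/2)\,x$ at
time $\log(2/\eta')$. It is supported in~$\widehat E$. Since $E$ is convex and
contains~$0$, we have $\theta_3(x)=\eta'x/2\in B(0,\eta')$ for $x\in E$.

The vector fields used are Lipschitz with constant~$C$. Hence
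$\theta=\theta_1\circ\theta_2\circ\theta_3$ satisfies $H(\theta)\le C$, and
$\psi(\theta(x))=\frac12\eta'\|T\|\,x$ for $x\in E$.
\end{proof}

Finally we construct the map which will be modified in the proof of
Theorem~\ref{thm1}.

\begin{lemma}\label{base}
Let $d\ge3$, $\lambda>2$ and $D=B(p,\lambda)$. For $0\le k\le d-2$ let
$D_k=B(a_k,r_k)$ be balls whose closures are pairwise disjoint and contained
in~$D$. Then there exists a quasiregular map $g\colon\R^n\to\R^n$ of degree
$d$ such that
\begin{align*}
g(x)&=p+P_d(x-p) &&\text{for } x\notin D,\\
g(a_0+r_0y)&=p+\lambda w(y) &&\text{for } y\in\overline\B,\\
g(a_k+r_ky)&=p+\lambda y &&\text{for } y\in\overline\B \text{ and } k\ge1.
\end{align*}
Moreover, $g^{-1}(D)=D_0\cup\dots\cup D_{d-2}$.
\end{lemma}
\begin{proof}
We may assume that $p=0$. Consider the point
$b=(0,\frac12,\dots,\frac12,\frac1d,0)\in\R^n$, with $n-3$ entries~$\frac12$.
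Its stabilizer in $\Gamma$ is trivial, while that of $v=A_db$ is generated by
a half-turn. Let $I$ be a similarity with $I(0)=v$ which conjugates $\iota$ to
this half-turn. If the ratio of $I$ is small, then the fibers of $Z\circ I$
near $\overline\B$ are the orbits of~$\iota$. As in the proof of
Lemma~\ref{insert} we find that $Z\circ I=\varphi\circ w$ with a
chart~$\varphi$.

Each preimage of $\varphi(0)=Z(v)$ under $P_d$ lies on the unit sphere and has
the form $x=Z(b')$, where $b'=A_d^{-1}\gamma(v)$ and $\gamma\in\Gamma$.
Conjugation by $A_d$ embeds the stabilizer of $b'$ into that of $\gamma(v)$,
which has order two. If this embedding is onto, then $P_d$ is injective
near~$x$. Otherwise the stabilizer of $b'$ is trivial. Then, for small ratio
of~$I$, the map $\psi=Z\circ A_d^{-1}\circ\gamma\circ I$ is a chart with
$\psi(0)=x$ and
\[
P_d\circ\psi=\varphi\circ w .
\]
We may assume that the charts belonging to different points $x$ are disjoint
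charts in $B(0,2)$. The second case occurs for $x=Z(b)$, and we denote the
corresponding chart by~$\psi_0$. For each of the other charts $\psi$ we
replace $P_d$ on $\psi(\B)$ by $\varphi\circ\theta\circ w\circ\psi^{-1}$,
where $\theta$ is a diffeomorphism supported in $\B$ such that
$\theta^{-1}(0)$ is not fixed by~$\iota$.

The resulting quasiregular map $g_0$ agrees with $P_d$ outside $B(0,2)$ and
thus has degree~$d$. It has local index $2$ at $\psi_0(0)$ and is locally
injective at the other preimages of $\varphi(0)$, of which there are therefore
$d-2$. Replace $\varphi(y)$ and $\psi_0(y)$ by $\varphi(ty)$ and $\psi_0(ty)$
with small $t>0$. Since $g_0$ and $\varphi$ are smooth local diffeomorphisms
on dense open sets, we obtain disjoint charts $\psi_0,\dots,\psi_{d-2}$ in $D$
such that $g_0\circ\psi_0=\varphi\circ w$ and $g_0\circ\psi_k=\varphi$ for
$k\ge1$.

By Lemma~\ref{disc} there are quasiconformal maps $\Psi_1$ supported in $D$
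and $\Psi_2$ supported in $P_d(D)=B(0,\lambda^{\alpha_d})$ such that
$\Psi_1(a_k+r_ky)=\psi_k(y)$ and $\Psi_2(\varphi(y))=\lambda y$ for
$y\in\overline\B$. Then $g=\Psi_2\circ g_0\circ\Psi_1$ satisfies the three
equations. Counting multiplicities, every point of $D$ has $d$ preimages in
the union of the~$D_k$, and hence no others.
\end{proof}

\section{Proof of Theorem~\ref{thm1}}\label{proof1}
We first construct a map $F$ on a union of balls $W_i$ and then realize it as
a return map of~$f$. The order in which the balls are visited is prescribed by
the map $\sigma\colon\N\to\N$ given by
\[
\sigma(q)=q\quad\text{and}\quad\sigma(2^jq)=2^j(q+2)
\quad\text{for odd } q \text{ and } j\ge1 .
\]
Note that
\begin{equation}\label{sigma}
\sigma^m(i)\le(2m+1)i\quad\text{for } i\in\N \text{ and } m\ge0 .
\end{equation}

Let $M\ge5$, $\lambda=20M$ and $\delta=1/(4dM)$. (The choice of $M$ matters
only for Theorem~\ref{thm2}.) For $i\in\N$ and $0\le k\le d-3$ we put
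\[
\rho_i=\delta\lambda^{-i},\quad z_i=M\rho_ie_1,\quad W_i=B(z_i,\rho_i)
\quad\text{and}\quad D_k=B(kM\delta e_1,\delta).
\]
The union $W$ of the $W_i$ is relatively compact in~$D_0$. Let
\[
\E=\{W_i\colon i\in\N\}\cup\{D_k\colon 1\le k\le d-3\}
\quad\text{and}\quad
Y=\B\setminus\bigcup_{E\in\E}E .
\]
The doubled balls $\widehat E$, $E\in\E$, are centered on~$L$, pairwise
disjoint and contained in $B(0,\frac14)$. Thus
\begin{equation}\label{E1}
\widehat E\setminus E\subset Y\quad\text{and}\quad
\widehat E\subset B(z_j,\tfrac12)\quad\text{for } E\in\E \text{ and } j\in\N .
\end{equation}
If $E=B(a,r)\in\E\setminus\{W_j\}$, then one of the numbers $|a|$ and $|z_j|$
is at least $\lambda$ times the other, and hence
\begin{equation}\label{E2}
|a-z_j|\ge\tfrac45\max\{|a|,|z_j|\}\ge\tfrac45Mr\ge4r .
\end{equation}

With $\Phi$ from Lemma~\ref{insert} we put
\[
\Phi_i(x)=\Phi(x)+\chi(\Phi(x))\,z_{\sigma(i)} .
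\]
Since $|z_j|<\frac16$ for all~$j$, the maps $\Phi_i$ are quasiconformal and
supported in~$\B$, with $H(\Phi_i)\le C$. We define a preliminary return map
$R\colon W\to\B$ by
\[
R(z_i+\rho_iy)=\Phi_i(w(y))\quad\text{for } y\in\B .
\]
Then $H(R)\le C$. In order to describe the iterates of $R$ we put
\begin{equation}\label{r}
r_{i,m}=\frac{\rho_i}{2}\prod_{l=1}^{m-1}\rho_{\sigma^l(i)}^{1/\alpha^l}
\quad\text{and}\quad B_{i,m}=B(z_i,r_{i,m})
\quad\text{for } i,m\in\N .
\end{equation}
By Lemma~\ref{insert} we have
$R(x)=z_{\sigma(i)}+\frac12P((x-z_i)/r_{i,1})$ for $x\in\overline{B_{i,1}}$,
while $|R(x)-z_{\sigma(i)}|>\frac12$ for all other $x\in W_i$. Since
$r_{\sigma(i),m}=\frac12(r_{i,m+1}/r_{i,1})^\alpha$, it follows
from~\eqref{P} that
\begin{equation}\label{pull}
W_i\cap R^{-1}\bigl(B(z_{\sigma(i)},\tfrac12)\bigr)=B_{i,1}
\quad\text{and}\quad
W_i\cap R^{-1}(B_{\sigma(i),m})=B_{i,m+1},
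\end{equation}
and, by induction, that
\begin{equation}\label{Rm}
R^m(x)=z_{\sigma^m(i)}+\frac12P^m\!\left(\frac{x-z_i}{r_{i,m}}\right)
\quad\text{for } x\in\overline{B_{i,m}} .
\end{equation}
By~\eqref{sigma} we have
\begin{equation}\label{sum}
\sum_{l=1}^\infty\frac{\sigma^l(i)}{\alpha^l}<\infty\quad\text{for } i\in\N .
\end{equation}
Thus $r_{i,m}$ decreases to a \emph{positive} limit $r_{i,\infty}$ as
$m\to\infty$. We put $U_i=B(z_i,r_{i,\infty})$. Then
\begin{equation}\label{U}
\overline{U_i}=\bigcap_{m=1}^\infty B_{i,m}\quad\text{and}\quad
R(U_i)=U_{\sigma(i)} .
\end{equation}

We now correct~$R$. Let $i,m\in\N$, $j=\sigma^m(i)$ and
$E\in\E\setminus\{W_j\}$. We call the components of
$B_{i,m}\cap R^{-m}(\widehat E)$ \emph{cells} of \emph{generation} $m$ with
\emph{target}~$E$. By~\eqref{E2}, Lemma~\ref{straight} applies to the ball
$\{2(x-z_j)\colon x\in E\}$. In view of~\eqref{E1} and~\eqref{Rm} it shows
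that there are $2^m$ such cells in~$W_i$, and that for each cell $V$ the map
$R^m\colon V\to\widehat E$ has an inverse $\psi_V$ with $H(\psi_V)\le C$.
Moreover, there is a quasiconformal map $\theta_V$ supported in $\widehat E$,
with $H(\theta_V)\le C$, such that
\[
\varphi_V=\psi_V\circ\theta_V\colon\widehat E\to V
\]
is a similarity on~$E$. We denote the ball $\varphi_V(E)$ by~$V^*$, and the
union of all balls $V^*$ by~$W^*$.

Since $R^m(\overline{B_{i,m+1}})\subset W_j$ and
$W_j\cap\widehat E=\emptyset$, we have
\begin{equation}\label{shell}
V\subset B_{i,m}\setminus\overline{B_{i,m+1}} .
\end{equation}
As the balls $\widehat E$ are pairwise disjoint, it follows that all cells are
pairwise disjoint. If $m\ge2$, then $R\circ\psi_V$ is an inverse branch of
$R^{m-1}$ with values in $B_{\sigma(i),m-1}$. So $R(V)$ is a cell of
generation $m-1$ with the same target, and $R\circ\psi_V=\psi_{R(V)}$. If
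$m=1$, then $R(V)=\widehat E$, and the last equation remains true if we put
$\psi_{\widehat E}=\theta_{\widehat E}=\varphi_{\widehat E}=\id$.

By Lemma~\ref{glue}, the map $\Theta$ which is given by
\[
\Theta=\psi_V\circ\theta_{R(V)}\circ\theta_V^{-1}\circ\psi_V^{-1}
\]
on each cell~$V$, and is the identity elsewhere, is quasiconformal. It maps
each $W_i$ onto itself. We define
\[
F=R\circ\Theta\colon W\to\B .
\]
Then $F=R$ on the set $X$ of points of $W$ which lie in no cell. On a cell $V$
we have $F=\varphi_{R(V)}\circ\varphi_V^{-1}$. If $V$ has generation $m$ and
target~$E$, we thus obtain
\begin{equation}\label{tele}
F^l=\varphi_{R^l(V)}\circ\varphi_V^{-1}\quad\text{on } V
\quad\text{for } 1\le l\le m .
\end{equation}
In particular, $F,\dots,F^m$ are similarities on $V^*$, and $F^m(V^*)=E$. The
other points of $W$ are dealt with by the following lemma.

\begin{lemma}\label{return}
Let $x\in W_i\setminus W^*$. Then either $x\in\overline{U_i}$, or
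$F^m(x)\in Y$ for some $m\in\N$. For almost all such $x$ we have
$H(x,F^l)\le C$ whenever $F^l(x)$ is defined.
\end{lemma}
\begin{proof}
Suppose first that $x$ lies in a cell $V$ of generation $m$ with target~$E$.
Since $x\notin V^*$, we have
$F^m(x)=\varphi_V^{-1}(x)\in\widehat E\setminus E\subset Y$. So $F^l(x)$ is
defined only for $l\le m$, and the bound follows from~\eqref{tele}.

Suppose now that $x\in X$. We claim that if $R(x)\notin Y$, then
$x\in B_{i,1}$ and $R(x)\in X\cap W_{\sigma(i)}$. Indeed, let
$R(x)\in E\in\E$. Then $x\in B_{i,1}$ by~\eqref{E1} and~\eqref{pull}. Since
$x$ lies in no cell of generation~$1$, we have $E=W_{\sigma(i)}$. If $R(x)$
were in a cell of generation~$m$, then $x$ would be in a cell of generation
$m+1$ by~\eqref{pull}. This proves the claim.

Thus the orbit of $x$ under $F$ agrees with that under $R$, and it stays in
$X$ until it reaches~$Y$. If $R(x),\dots,R^m(x)\notin Y$, then the claim
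and~\eqref{pull} show that $x\in B_{i,m}$. Hence $x\in\overline{U_i}$ if $Y$
is never reached. Moreover, if $l\ge2$ and $F^l(x)$ is defined, then
$x\in B_{i,l-1}$. So~\eqref{Rm} yields
\[
H(x,F^l)=H(x,R^l)\le H(R)H(P^{l-1})\le C
\]
for almost all such~$x$. For $l=1$ we have $H(x,F)\le H(R)\le C$.
\end{proof}

Next we define~$f$. Put
\[
p=-Me_1,\quad D=B(p,\lambda)\quad\text{and}\quad D_*=D_{d-2}=B(p,1),
\]
and let $g$ be the map given by Lemma~\ref{base} for the balls
$D_0,\dots,D_{d-2}$. Then $g(0)=g(p)=p$, and the inverse of
$g\colon D_*\to D$ is
\[
\kappa(x)=p+\frac{x-p}{\lambda}.
\]
The balls $\kappa^l(\B)$, $l\ge0$, are pairwise disjoint subsets of~$D$, and
they lie in $D_*$ for $l\ge1$. By~\eqref{w} we have
\begin{equation}\label{gW}
g(z_i+\rho_iy)=p+\lambda^{1-i}(Me_1+w(y))=\kappa^{i-1}(w(y))
\quad\text{for } y\in\B
\end{equation}
and
\begin{equation}\label{gW2}
D_0\cap g^{-1}(\kappa^{i-1}(\B))=W_i .
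\end{equation}
We put
\[
f(x)=
\begin{cases}
\kappa^{i-1}(F(x)) & \text{if } x\in W_i \text{ for some } i\in\N,\\
g(x) & \text{if } x\notin W.
\end{cases}
\]
By Lemma~\ref{glue}, the map $\Psi$ which equals
$\kappa^{i-1}\circ\Phi_i\circ\kappa^{1-i}$ on $\kappa^{i-1}(\B)$ for all
$i\in\N$ and is the identity elsewhere is quasiconformal. By~\eqref{gW}
and~\eqref{gW2} we have $f=\Psi\circ g\circ\Theta$ on~$D_0$, while $f=g$
outside a compact subset of~$D_0$. Hence $f$ is quasiregular, of polynomial
type and of degree~$d$. Furthermore,
\begin{equation}\label{fl}
f^l=\kappa^{i-l}\circ F\quad\text{on } W_i\quad\text{for } 1\le l\le i .
\end{equation}
In particular, $f^i=F$ on~$W_i$.

We show that $f$ is uniformly quasiregular. To this end we split $\R^n$ into
the three sets
\[
G=D_1\cup\dots\cup D_{d-2}\cup W^*,\quad W\setminus W^*
\quad\text{and}\quad N=\R^n\setminus(G\cup W).
\]
Note that $Y\subset N$. The complement of $D$ is forward invariant. There $f$
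is conjugate to $P_d$ by a translation, and $f^k\to\infty$ uniformly. If
$x\in N\setminus D_0$, then $f(x)\notin D$ by Lemma~\ref{base}. If
$x\in N\cap D_0$ and $x\ne0$, then $f(x)\ne p$, and by~\eqref{gW2} the point
$f(x)$ lies in none of the balls $\kappa^l(\B)$. Its orbit thus spends a
finite number of steps, possibly zero, in~$D_*$, where $f$ is a similarity.
It then reaches $D\setminus(D_*\cup\B)$ and leaves $D$ in the next step.
Consequently,
\begin{equation}\label{escape}
f^k(x)\to\infty\quad\text{for } x\in N\setminus\{0\},
\end{equation}
and for almost all $x\in N$ and all $k\in\N$ we have
\[
H(x,f^k)\le K_0,\quad\text{where}\quad K_0=H(f)^2\sup_{m\in\N}H(P_d^m)<\infty .
\]
Let now $x\in W\setminus W^*$. By~\eqref{fl}, up to the time at which the
orbit of $x$ under $F$ reaches~$Y$, if it ever does, each iterate of $f$ has
the form $\kappa^j\circ F^l$ near~$x$. Thus Lemma~\ref{return} and the
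estimate on $N$ give $H(x,f^k)\le CK_0$ for all $k$ and almost all
$x\in W\setminus W^*$. Finally, $f$ is locally a similarity on the open
set~$G$, so the steps taken before an orbit first leaves $G$ do not contribute
to the distortion. Altogether,
\[
H(f^k)\le CK_0\quad\text{for all } k\in\N .
\]

It remains to identify the Fatou components. By~\eqref{shell} we have
$\overline{U_i}\subset X$. Thus~\eqref{U} and~\eqref{fl} give
\begin{equation}\label{orbit}
f^l(U_i)=\kappa^{i-l}(U_{\sigma(i)})\quad\text{for } 1\le l\le i .
\end{equation}
Hence the iterates of $f$ are uniformly bounded on~$\overline{U_i}$. A bounded
family of $K$-quasiregular maps is normal \cite[Theorem~III.1.11]{Rickman},
so $U_i$ lies in the Fatou set. By~\eqref{shell} we also have
$\partial B_{i,m}\subset X$, and hence $F^m=R^m$ on this sphere. Now~\eqref{E1}
and~\eqref{Rm} show that
\[
F^m(\partial B_{i,m})=\partial B(z_{\sigma^m(i)},\tfrac12)\subset
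Y\setminus\{0\}.
\]
By~\eqref{escape} the iterates of $f$ tend to $\infty$ on $\partial B_{i,m}$.
Since $r_{i,m}\to r_{i,\infty}$, every point of $\partial U_i$ is a limit of
escaping points, while its own orbit is bounded. Hence
$\partial U_i\subset J(f)$, and $U_i$ is a component of the Fatou set. By
complete invariance, so are all the balls in~\eqref{orbit}.

The forward images of $U_{2^j}$ which lie in $\B$ are, for $j\ge1$, precisely
the balls $U_{2^jq}$ with odd~$q$. These are infinitely many distinct
components, so $U_{2^j}$ is a wandering domain. Different values of $j$ give
disjoint forward orbits. This proves~(i).

If $i$ is odd, then $z_i$ is a periodic point of period $i$ by~\eqref{fl}, and
near $z_i$ we have $f^i(x)=z_i+\frac12P((x-z_i)/r_{i,1})$. Thus $f$ has a
superattracting cycle of every odd period. This proves~(ii).\qed

\begin{remark}
The construction works for every map $\sigma\colon\N\to\N$
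satisfying~\eqref{sum}, and it yields Fatou components $U_i$ with
$f^i(U_i)=U_{\sigma(i)}$. For $\sigma(i)=i+1$ we obtain a map with a wandering
domain for which no branch point in $\R^n$ is recurrent. Indeed, there are no
branch points in~$G$. By Lemma~\ref{return} and~\eqref{escape}, every other
point escapes, or is strictly preperiodic and eventually mapped to~$p$, or lies
in some $\overline{U_i}$ and never returns to~$W_i$.
\end{remark}

\section{Proof of Theorem~\ref{thm2}}\label{proof2}
The Julia set of the map just constructed contains the sphere $\partial U_1$,
so $\dim J(f)\ge n-1$. We fix $s>n-1$ and show that $\dim J(f)\le s$ if $M$ is
large. Note that $s>2>\alpha$ and $\alpha^s>2$.

First we estimate the cells in~$W_i$. Let $m\in\N$ and $j=\sigma^m(i)$. If
$V\subset W_i$ is a cell of generation $m$ with target $E=B(a,r)$,
then~\eqref{diam} and~\eqref{Rm} give
\[
\diam V\le C\alpha^{-m}r_{i,m}\,\omega(E),\quad\text{where}\quad
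\omega(E)=\frac{r}{|a-z_j|}\,\bigl(2|a-z_j|\bigr)^{1/\alpha^m}.
\]
We always have $2|a-z_j|\le1$, and if $E=W_l$ with $l<j$, then
$2|a-z_j|\le 2|z_l|\le\lambda^{-l}$. Together with~\eqref{E2} this yields
\[
\frac M2\,\omega(E)\le
\begin{cases}
1 & \text{if } E=D_k,\\
\lambda^{j-l} & \text{if } E=W_l \text{ and } l>j,\\
\lambda^{-l/\alpha^m} & \text{if } E=W_l \text{ and } l<j.
\end{cases}
\]
Thus the sum of $\omega(E)^s$ over $E\in\E\setminus\{W_j\}$ is at most
$d(2/M)^s$ if $m=1$, and at most $(d+j)(2/M)^s$ in general. For $m\ge2$ we have
$j\le 2m\sigma(i)$ by~\eqref{sigma}, and
$r_{i,m}^s\le\rho_i^s\lambda^{-\sigma(i)}$ by~\eqref{r}. Hence, for all
$m\in\N$,
\[
r_{i,m}^s\sum_{E\ne W_j}\omega(E)^s\le dm\left(\frac2M\right)^s\rho_i^s .
\]
As there are $2^m$ cells for each target, summation over all cells in $W_i$
gives
\[
\sum_{V\subset W_i}(\diam V)^s\le
d\left(\frac{2C}{M}\right)^s\rho_i^s\sum_{m=1}^\infty
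m\left(\frac{2}{\alpha^s}\right)^m .
\]
The series converges, and $C$ depends only on~$n$. We can therefore choose $M$
such that
\begin{equation}\label{half}
\sum_{V\subset W_i}(\diam V^*)^s\le\frac12(\diam W_i)^s
\quad\text{for all } i\in\N .
\end{equation}

We call a ball \emph{good} if some iterate $f^k$, $k\ge0$, maps it by a
similarity onto $D$ or onto one of the~$W_i$. The ball $D_*$ and the balls in
$\E$ are good, and by~\eqref{tele} and~\eqref{fl} so are all the balls~$V^*$.
We claim that for every good ball $B$ the set $J(f)\cap B$ can be covered by a
set of dimension at most $n-1$ and countably many good balls $B_l$ satisfying
\begin{equation}\label{cover}
\sum_l(\diam B_l)^s\le\frac12(\diam B)^s .
\end{equation}
By the invariance of $J(f)$ it suffices to prove this for $B=D$ and $B=W_i$.
Escaping points lie in the Fatou set, so~\eqref{escape} implies that
\[
J(f)\subset\{0\}\cup D_*\cup\bigcup_{E\in\E}E\subset D .
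\]
The radii of $D_*$ and the balls in $\E$ add up to less than~$2$, while $D$
has radius $\lambda\ge100$. This proves the claim for $B=D$. By
Lemma~\ref{return} and~\eqref{escape} we have
\[
J(f)\cap W_i\subset\partial U_i\cup\bigcup_{k\ge0}f^{-k}(0)\cup
\bigcup_{V\subset W_i}V^* .
\]
The backward orbit of $0$ is countable, so the claim for $B=W_i$ follows
from~\eqref{half}.

Starting with $D$ and applying the claim repeatedly, we obtain a countable
union $J_0$ of sets of dimension at most $n-1$ with the following property.
For each $k\in\N$ the set $J(f)\setminus J_0$ is covered by balls $B_l$ with
\[
\sum_l(\diam B_l)^s\le2^{-k}(\diam D)^s .
\]
Hence $J(f)\setminus J_0$ has $s$-dimensional Hausdorff measure zero. Since
$\dim J_0\le n-1$, we conclude that $\dim J(f)\le s$.\qed

\end{document}
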